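# A Randomized Algorithm for Navigation with Polylogarithmic Ratio

Claude

*Autonomous unpublished manuscript*

## Abstract

A robot travels back and forth between a point $s$ and a wall at distance $n$, among unknown axis-parallel rectangular obstacles. Blum and Chalasani showed that a deterministic robot can keep its $i$th trip within a factor $O(\sqrt{n/i})$ of the shortest path, and that the resulting average over any number $k\le n$ of trips is optimal for deterministic robots. We give a randomized algorithm whose $i$th trip, for every $i\le n$, has expected length $O(\log^{c}(2n/i))$ times the shortest path, where $c$ is an absolute constant. Even for a single trip, the best previous ratio was $O(n^{4/9}\log n)$. We also prove an $\Omega(\log n)$ lower bound for one trip, so the randomized ratio of the wall problem is $(\log n)^{\Theta(1)}$. The algorithm is built from two recursive procedures, one that moves and one that searches. Neither is reliable alone, but the speed of the first and the success probability of the second add up to at least $1-o(1)$.

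## 1 Introduction

A courier must cross a warehouse district several times a day, and has no map of it. When a building blocks her way, she cannot tell whether she has met a rare obstruction on a good street or the first of many on a bad one. She can try another street, but the experiment is paid for on foot. How much farther must she walk than a colleague with a map, and how quickly does the difference shrink with experience?

We study this question for a point robot among axis-parallel rectangles, whose goal is a vertical line at distance $n$. This is the *wall problem* of Blum, Raghavan and Schieber [7]. Performance is measured by the *competitive ratio*, the distance walked divided by the length of the shortest path. For deterministic robots the answer is known. The ratio is $\Theta(\sqrt n)$ for one trip [15, 7]. Blum and Chalasani [5] proved that it is $\Theta(\sqrt{n/k})$ for $k\le n$ trips, and achieved $O(\sqrt{n/i})$ on the $i$th trip for all $i\le n$ at once.

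Berman, Blum, Fiat, Karloff, Rosén and Saks [4] showed that randomization helps, with a one-trip ratio of $O(n^{4/9}\log n)$. We know of no later improvement. Here we show that randomization removes the polynomial dependence altogether. The square root in the theorem of [5] can be replaced by a fixed power of the logarithm, over the whole range of $i$.

**Related Work.** Karloff, Rabani and Ravid [13] obtained a randomized lower bound of $\Omega(\log\log n)$ through a connection with server problems. For the server problem on the line that underlies this connection, Blum, Karloff, Rabani and Saks [6] proved $\Omega(\log n/\log\log n)$. Bubeck, Coester and Rabani [8] proved $\Omega(\log n)$ for task systems on every $n$-point metric. Section 3 adapts this line of argument to a scene of width $n$.

Sampling has been used to approximate shortest paths in the grids that arise from edit distance [1, 14], but those algorithms may inspect any part of the grid without traveling to it. We borrow multiplicative weights [12], occasional paid observations [9], and learning from pairwise comparisons [10]. The use of a uniform random factor to turn a comparison into a statement about expectations goes back to Bell and Cover [3].

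## 2 The model, and our results

A *scene* is a finite set of axis-parallel rectangles with disjoint interiors and sides of length at least 1. Their corners need not have integer coordinates. The robot may walk anywhere outside their interiors, including between two rectangles that touch. It knows its own position and senses obstacles only by contact. Odd-numbered trips go from $s=(0,0)$ to the wall $x=n$, where $n$ is a positive integer, and even-numbered trips return to $s$.

Let $L=L(S)\ge n$ be the length of the shortest path from $s$ to the wall in scene $S$. Let $R_i(S)$ be the length of the $i$th trip of strategy $R$. The scene is fixed before the robot tosses its coins. The *per-trip* and *cumulative* ratios are

$$\rho_i(R,n)=\sup_S\frac{\mathbb E\,R_i(S)}{L(S)},\qquad \rho(R,n,k)=\sup_S\frac{\sum_{i\le k}\mathbb E\,R_i(S)}{k\,L(S)}.$$

We first show that $\rho_1(R,n)=\Omega(\log n)$ for every $R$. Our main result, Theorem 9, is a strategy that knows neither $L$ nor $k$ and satisfies

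$$\rho_i(R,n)=O\!\left(\log^{98}(2n/i)\right),\qquad \rho(R,n,k)=O\!\left(\log^{98}(2n/k)\right)$$

for all $i,k\le n$. Here $\log$ is to base 2.

The parameters are chosen for ease of checking, and we do not determine the best exponent. We also leave open whether a constant ratio is possible for $k$ much smaller than $n$. We treat only the wall. For the relation between this problem and that of reaching a point, see [7, 2].

## 3 A Lower Bound for Randomized Robots

**Theorem 1** *Every randomized strategy $R$ has $\rho_1(R,n)=\Omega(\log n)$, and hence $\rho(R,n,k)=\Omega((\log n)/k)$.*

**Proof:** Let $C_0=\{0\}$ and $C_j=C_{j-1}\cup(C_{j-1}+2\cdot3^{j-1})$. The set $C_j$ has diameter less than $3^j$, and its two halves are more than $3^{j-1}$ apart. The copies of $C_j$ that make up $C_d$ are its *level-$j$ clusters*.

A *word* on a level-0 cluster is its single point. A random word on a level-$j$ cluster consists of six independent *blocks*, each a random word on a uniformly chosen half. It has $6^j$ letters, and each point of the cluster occurs $3^j$ times in expectation.

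Let $d$ be the largest integer with $d6^d\le n$, and concatenate $d$ independent words on $C_d$. For the $p$th letter, fill the strip $p-1\le x\le p$ with a stack of rectangles. They touch at the heights $ny$, for all $y\in C_d$ other than that letter. Each stack extends a further $n^23^d$ above and below $nC_d$.

*The robot's cost.* Let $ny_p$ be the height at which the robot first reaches $x=p-\frac12$, and let $y_0=0$. If it passes outside the stack, let $y_p$ be any point of $C_d$ other than the letter. In either case its walk has length at least $n\sum_p|y_{p+1}-y_p|$.

Let $\Phi_p(y)$ be the expected number of occurrences of $y$ after position $p$, given the first $p$ letters. The current level-$j$ word has at most five unstarted blocks, and each contributes $3^{j-1}/2$ at every point of that word's cluster. If the smallest cluster containing $y\ne y'$ has level $j$, only the levels below $j$ distinguish them. Therefore

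$$|\Phi_p(y)-\Phi_p(y')|\le\tfrac54\,3^{j-1}\le\tfrac54|y-y'|.$$

The robot determines $y_p$ before touching the next stack. If the next letter is $y_p$, then $|y_{p+1}-y_p|\ge2$. Hence

$$\mathbb E\,\Phi_p(y_p)\le\mathbb E\,\Phi_{p+1}(y_{p+1})+\tfrac74\,\mathbb E|y_{p+1}-y_p|.$$

Since $\Phi_0=d3^d$, the expected length of the walk is at least $\frac47nd3^d$.

*The shortest path.* Let $F_j(m)$ be the expected least movement of a point that stays in $C_j$, starts anywhere, and avoids the successive letters of $m$ independent words. We show that $F_j(m)\le3^j(\alpha_jm+2)$, where $\alpha_1=4$ and $\alpha_j\le300/j$. The case $j=1$ is immediate.

At level $j+1$, divide the $6m$ blocks into groups of $g=\lceil(24/\alpha_j)^2\rceil$. During each group, stay in the half that is chosen less often. A sum of $g$ random signs has expected absolute value at least $\sqrt g/2$, so this half receives at most $g/2-\sqrt g/4$ blocks in expectation. Including the move to its starting point, a full group costs at most

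$$3^j\bigl(\alpha_j(g/2-\sqrt g/4)+2\bigr)+3^{j+1}\le3^j(\alpha_jg/2-1).$$

A final group of $g'<g$ blocks costs at most $3^j(\alpha_jg'/2+5)$. Summing gives the claim with $\alpha_{j+1}=\alpha_j-2/g$. Since $0<\alpha_{j+1}\le\alpha_j-\alpha_j^2/300$, we have $1/\alpha_{j+1}\ge1/\alpha_j+1/300$.

Thus $\mathbb E L\le n+n(3^d+F_d(d))\le304\,n3^d$, and the ratio is $\Omega(d)=\Omega(\log n)$. ∎

## 4 A Polylogarithmic Algorithm

### 4.1 Steps and a Hidden Clock

Fix a length $u\ge1$, and measure all heights in units of $u$. Our bounds on cost hold for every $u$. Our guarantees of progress assume $u\ge L/n$, and Sections 4.5 and 4.6 explain how $u$ is chosen.

The horizontal lines at integer heights are *grid lines*. The vertical lines $x=p/2$, for integers $p$, are *checkpoints*. A point with abscissa $x$ lies in *column* $\lfloor2x\rfloor$. The robot is *pinned* when it is on a grid line and touches the left side of an obstacle at a point other than a corner.

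The robot moves right along a grid line until it is pinned. It then follows the side of the obstacle toward a specified target height, going up in case of a tie. If it meets another grid line strictly before a corner, it is pinned again. Otherwise it turns the corner, follows the horizontal edge, returns along the right side to the grid line it last left, and continues to the right. These detours resemble the $\tau$-paths of [5].

We cut this motion into *steps*. A step ends when the robot reaches a new checkpoint or becomes pinned. Each step is *aimed* at a target height, which matters only if the step starts pinned. A step that reaches a new checkpoint is an *advance*. A step between two pinned positions on the same obstacle is a *slide*. A *state* records the position between steps and the grid line to which it belongs. We write $y(z)$ for the height of state $z$.

A trip ends when the robot first touches the wall. In the analysis we let procedures run on regardless, with steps from the wall doing nothing.

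**Fact 1** *(a) A step has length at most $2u$ and changes the height by at most 1.*

*(b) There are at most four states for each column and grid line.*

*(c) Suppose $D$ consecutive steps are aimed into an interval $I$, include $G$ advances, and do not reach the wall. Let $\delta$ and $\delta'$ be the distances of the initial and final heights from $I+[-1,1]$. Then*
$$\delta'\le\max\{\delta-D+2G+1,\,0\}+2G+1.$$

Part (a) is immediate. For (b), the state is on the grid line at the checkpoint, or at the checkpoint on an upper or lower detour, or pinned. Each possibility is unique because obstacles have width at least 1. For the same reason, every step from a pinned state is a slide or an advance. Every step other than an advance ends pinned, so at most $2G+1$ steps are not slides. A slide replaces the distance $\delta$ by at most $\max\{\delta-1,0\}$, which gives (c).

Fix a shortest path. For $0\le p<2n$, let $\gamma_p$ be the height at which it first meets the checkpoint $x=(p+1)/2$. Define the *clock* by

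$$\Lambda_0=0,\qquad\Lambda_{p+1}=\Lambda_p+1+|\gamma_{p+1}-\gamma_p|\quad(p\le2n-2),\qquad\Lambda_{2n}=\infty.$$

For a state $z$ in column $p$, write $\gamma(z)=\gamma_p$ and $\Lambda(z)=\Lambda_p$. The robot knows neither quantity.

**Fact 2** *Before the wall, $|\gamma(z)|\le n$ and $\Lambda(z)\le3n$. Along a sequence of steps, the number of advances and the total variation of $\gamma$ are at most the increase of the clock. If the robot is pinned at $z$, then $\gamma(z)$ is not strictly between the bottom and top of the obstacle.*

The last statement holds because the next checkpoint passes through the interior of that obstacle.

### 4.2 An Overview of the Algorithm

We want to increase the clock by one unit for every $\mathrm{polylog}(n)$ steps. We arrange intervals of heights, called *cells*, in a tree. For each cell we construct a procedure that makes progress whenever $\gamma$ lies in the cell. The tree has nearly $\log n$ levels, so we can afford to lose only a factor $1+O(1/\log n)$ at each.

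There are two difficulties. The first is that the robot cannot measure progress. It can only try two procedures from the same state and see which gets farther. Section 4.4 shows that this is enough, provided each procedure is repeated a uniformly random number of times.

The second is that trying every child of a cell many times multiplies the cost at every level. We therefore use two procedures. Ride moves forward and examines only a small sample of the children. Search examines every child, but makes at most one recursive search in each, and returns a short list of children. If many children allow fast progress, Ride is fast. If few do, the child containing $\gamma$ stands out and Search lists it. Theorem 5 makes this tradeoff exact enough to survive the recursion.

### 4.3 The Cell-Tree

The tree depends on a positive integer $w$, which will be 1 on the first trip. Throughout, $n/w$ is assumed to exceed a sufficiently large absolute constant. Let $\ell$ be the least even integer with $\ell\ge\ln(n/w)$, and put

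$$\epsilon=1/\ell,\qquad K=\ell^{32},\qquad\sigma_j=wK^j,\qquad h_j=2(\ell-j)\,\sigma_{j+2}.$$

Let $J$ be the largest integer with $\sigma_J\le n$. Then $J\epsilon\le1/(32\ln\ell)$, which is as small as we wish.

A *level-$j$ cell* is an interval $v=[o(v)-h_j,\,o(v)+h_j]$. Its $K$ *children* are obtained by cutting it into $K$ equal parts and extending each by $2\sigma_{j+1}$ at both ends. They are cells of level $j-1$, and

$$\text{for every }y\in v,\text{ some child contains }[y-2\sigma_{j+1},\,y+2\sigma_{j+1}].\tag{1}$$

The *root* is the level-$J$ cell centered at 0. By (1), one of its children contains $[-n,n]$. The recursion stops at level 0, whose children serve only as labels.

The *zone* of $v$ is $I(v)=[o(v)-2h_j,\,o(v)+2h_j]$. It contains the zones of the children. A state $z$ is *near* $v$ if it is not on the wall and $|y(z)-o(v)|\le4h_{j+1}$.

All our steps are aimed into the zone of the root. By Fact 1(c), all states before the wall then have $|y(z)|\le2h_J+4n+2$. They are therefore near the root. When $w=1$, Fact 1(b) shows that at most $n^4$ states can occur.

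A *move* for $v$ is a randomized procedure that takes steps aimed into $I(v)$, and may walk known steps backward. On termination it knows a *route*, a sequence of forward steps from its initial state to its final state. Its *cost* is the number of steps walked in either direction. Every call uses fresh coins. If a move $P$ for a level-$j$ cell takes $z$ to the random state $z'$, its *speed* at $z$ is

$$e(P,z)=\frac1{\sigma_j}\,\mathbb E\min\{\Lambda(z')-\Lambda(z),\;2\sigma_j\}.$$

At level 0 we use exhaustive search.

**Lemma 2** *Let $D=5h_1$. Each level-0 cell $v$ has a move* Explore$(v)$ *of cost $O(wD)$ whose route has at most $D$ steps. During the move, the robot always knows a path of at most $3D$ steps back to its initial state $z$. If $z$ is near $v$ and $|\gamma(z)-o(v)|\le2h_0-w$, its speed at $z$ is at least 1.*

**Proof:** See the Appendix.

For bounding costs we put $A_j=(1+12\epsilon)^j\ell^{98}\sigma_j$. Since $5h_{j+1}\le10\ell K^3\sigma_j$, we have

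$$A_j\le2\ell^{98}\sigma_j\quad(0\le j\le J),\qquad5h_{j+1}\le10\epsilon KA_{j-1}\quad(1\le j\le J).\tag{2}$$

### 4.4 Sprints and Duels

Put $T=\ell$, $N=\ell^3$ and $M=2\ell^{28}$, so that $NMT=2K$. A *sprint* of a move $P$ chooses $\tau$ uniformly from $\{0,\dots,T-1\}$ and calls $P$ that many times in succession.

Let $v$ be a cell of level $j\ge1$. A *relay* in $v$ is a move of the following form.

1. Take $5h_{j+1}$ steps aimed at $o(v)$. We call this the *approach*.
2. Perform $N$ *rounds* of $M$ sprints each. Every sprint uses a move for some child of $v$.

In each round one sprint, chosen uniformly, is *audited*. The choice is independent of the route through the end of that round. Suppose the audited sprint went from $X$ to $Y$. The robot retraces it to $X$, holds some duels there, and walks to $Y$ again.

In a *duel*, the robot makes a fresh sprint of a move $P$ from $X$ and then retraces it. The move $P$ *wins* if this sprint ends in a later column than $Y$, and *loses* otherwise. Duels affect the route only in later rounds.

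Suppose the relay starts at a state $z$ near $v$. Call a state $z'$ *early* if $\Lambda(z')<\Lambda(z)+2\sigma_j$ and $z'$ can be reached by the approach followed by steps aimed into $I(v)$. Fewer than $2\sigma_j$ advances lead to such a state. Fact 1(c), applied to the approach and then to the remaining steps, gives $|y(z')-o(v)|\le2h_j+4\sigma_j\le3h_j$. Hence

$$\text{every early }z'\text{ is near every child of }v,\text{ and }|\gamma(z')-\gamma(z)|<2\sigma_j.\tag{3}$$

The *score* of a sprint of the relay from $X$ to $Y$ is

$$\xi=\min\Bigl\{1,\frac{\Lambda(Y)-\Lambda(X)}{T\sigma_{j-1}}\Bigr\}$$

if $Y$ is early, and $\xi=1$ otherwise. Let $\xi_r$ be the score of the sprint audited in round $r$.

**Lemma 3** *(a) The speed of the relay at $z$ is at least $\frac2N\,\mathbb E\sum_r\xi_r$.*

*(b) Let $P$ be a move for a child of $v$. Let $\phi\le1$ be a function on states such that $\phi(z')\le e(P,z')$ for all early $z'$. Fix the sprint audited in round $r$, and let $X'$ be the end of $P$'s sprint in a duel against it. Then*
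$$\mathbb E\bigl[\mathbf 1\{P\text{ loses}\}\,\phi(X')\bigr]\le\xi_r+2\epsilon.$$

**Proof:** (a) The sum of all $NM$ scores, multiplied by $T\sigma_{j-1}$, is at most $2\sigma_j$. If the relay ends at an early state, it is also at most the increase of the clock. Finally, $\mathbb E\,\xi_r$ is the expected average score in round $r$.

(b) If $\xi_r=1$ there is nothing to prove. Otherwise the audited sprint goes from some $X_0$ to an early state $Y$. Let $X_1,\dots,X_T$ be the states produced by successive calls of $P$ from $X_0$. Let $\chi_a$ indicate that $X_a$ is in a column no later than $Y$. If $\chi_a=1$, then $X_a$ is early. The clock never decreases along a route, so

$$\sum_{a=0}^{T-1}\chi_a\min\{\Lambda(X_{a+1})-\Lambda(X_a),\,2\sigma_{j-1}\}\le\Lambda(Y)-\Lambda(X_0)+2\sigma_{j-1}.$$

The $a$th term has expectation at least $\sigma_{j-1}\mathbb E[\chi_a\phi(X_a)]$. Divide by $T\sigma_{j-1}$, and recall that $X'=X_\tau$ with $\tau$ uniform. ∎

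We will multiply a weight by $1+\epsilon$ after a win and by $1-\epsilon$ after a loss. The *lead* in a sequence of duels is the number of wins minus the number of losses. Since $\ln(1\pm\epsilon)\ge\pm\epsilon-\epsilon^2$, a sequence of at most $N$ duels multiplies the weight by at least

$$\exp(\epsilon\cdot\text{lead}-\epsilon^2N).\tag{4}$$

### 4.5 An Algorithm for the First Trip

In this section $w=1$. Put $B=\ell^{17}$ and $m=\ell^{23}$. A nonempty set of children is *short* if it has at most $\ell^{16}$ members.

For each nonempty set $\mathcal C$ of children of $v$ we define a move Ride$(v,\mathcal C)$. We write Ride$(v)$ when $\mathcal C$ contains all the children. We also define a procedure Search$(v)$, which ends where it started and returns a short set of children. At level 0, every Ride is Explore$(v)$, and Search returns an arbitrary child without moving.

At higher levels the robot keeps records that we call *scouts*. A scout for a child $c$ holds a move, initially Ride$(c)$, and a weight, initially 1. It also holds a number $\nu$ drawn uniformly from $\{1,\dots,N/2\}$. When a scout attends an audit, its move fights one duel and its weight is multiplied by $1\pm\epsilon$ accordingly. Two further rules apply.

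- If the weight reaches $B$ or more, the scout is *flagged*. Its weight becomes 0 and it fights no more duels.
- At the scout's $\nu$th loss, the robot calls Search$(c)$ *from the end of the losing sprint*, before retracing that sprint. If the result is $\mathcal L$, the scout's move becomes Ride$(c,\mathcal L)$ and its weight is reset to 1.

Thus each scout searches at most once.

**Procedure** Ride$(v,\mathcal C)$.

1. Create $N$ *teams* of $m$ scouts. Each scout is for an independent, uniformly random member of $\mathcal C$.
2. Perform a relay in $v$. For each sprint of round $r$, draw a scout of team $r$ with probability proportional to its weight, and use its move. If all these weights are 0, use the first scout.
3. The audit of round $r$ is attended by the scouts of teams $r+1,\dots,N$.

A *guest* is an additional scout that attends every audit and belongs to no team. Guests have no effect on the route.

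**Procedure** Search$(v)$.

1. Perform Ride$(v)$ with one guest for each child, and retrace the route.
2. Return the set of children whose guests were flagged, if this set is short. Otherwise return an arbitrary child.

A guest for a random child competes against scouts with the same distribution as itself, so it is rarely flagged.

**Lemma 4** *Add to* Ride$(v,\mathcal C)$ *a guest for a uniformly random member of $\mathcal C$. From any initial state, the guest is flagged with probability at most $3/B$.*

**Proof:** See the Appendix.

The next theorem is the center of the analysis. Put $\theta_j=1-19j\epsilon$, which is at least $\frac12$ for $j\le J$.

**Theorem 5** *Let $z$ be near the level-$j$ cell $v$, and let $c$ be a child of $v$ that contains $\gamma(z)$. Then:*

*(a) $e(\mathrm{Ride}(v),z)+\Pr[\,\mathrm{Search}(v)\text{ from }z\text{ returns a set containing }c\,]\ge\theta_j$.*

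*(b) $e(\mathrm{Ride}(v,\mathcal L),z)\ge\theta_j$ for every short set $\mathcal L$ that contains $c$.*

**Proof:** For $j=0$, both parts follow from Lemma 2. Let $j\ge1$ and $\theta=\theta_{j-1}$. Consider Ride$(v,\mathcal C)$ from $z$, for any $\mathcal C$, with a guest for $c$. Condition on all sprints of the relay and on which are audited. The guest's coins are independent of these. We will prove

$$\Pr[\text{the guest is flagged}]+\frac2N\sum_r\xi_r\ge\theta-16\epsilon.\tag{5}$$

By (1) and (3), some child $c'$ of $c$ contains $\gamma(z')$ for every early state $z'$. The induction hypothesis therefore applies to $c$ and $c'$ at every early state. Let $q(z')$ be the probability that Search$(c)$ from $z'$ returns a set containing $c'$. For a duel of Ride$(c)$ at audit $r$, Lemma 3(b) with $\phi=\theta-q$ gives

$$\mathbb E\bigl[\mathbf 1\{\text{loss}\}(\theta-q(X'))\bigr]\le\xi_r+2\epsilon.\tag{6}$$

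For a duel of Ride$(c,\mathcal L)$, where $\mathcal L$ is short and contains $c'$, the same lemma with $\phi=\theta$ gives

$$\theta\Pr[\text{loss}]\le\xi_r+2\epsilon.\tag{7}$$

By (4), a lead of $2\epsilon N$ multiplies a weight by at least $e^\ell\ge B$. So the guest is flagged if it obtains such a lead with either of its two moves.

Let $r^*$ be the least integer in $\{0,\dots,N\}$ such that

$$\sum_{r>r^*}(\theta-2\xi_r)\le8\epsilon N.\tag{8}$$

Define three events concerning the first $r^*$ audits:

- $F$: the guest is flagged without having searched.
- $U$: the guest searches.
- $H$: the guest searches and obtains a set containing $c'$.

The events $F$ and $U$ are disjoint, and $H\subseteq U$.

*The guest is likely to be flagged or to search.* Suppose $\nu\le r^*/2-\epsilon N$ and neither $F$ nor $U$ occurs. Then the guest has fewer than $\nu$ losses in $r^*$ duels, so its lead exceeds $2\epsilon N$. This contradicts its not being flagged. Hence

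$$\Pr[F]+\Pr[U]\ge r^*/N-3\epsilon.\tag{9}$$

*Failed searches are paid for by the scores.* Sample in advance, independently of $\nu$, a duel of Ride$(c)$ for every audit. The guest searches at audit $r$ exactly when it loses that duel, and the earlier duels contain $\nu-1$ losses and have not flagged it. The condition on the earlier duels is independent of duel $r$ and has probability at most $2/N$. Multiplying (6) by this probability and summing over $r\le r^*$, we get

$$\theta\Pr[U]-\Pr[H]\le\frac2N\sum_{r\le r^*}\xi_r+4\epsilon.\tag{10}$$

*A successful search leads to a flag.* Condition on a search at audit $r_0\le r^*$ that returns a particular set containing $c'$. Since (8) fails with $r_0-1$ in place of $r^*$,

$$\sum_{r>r_0}(\theta-2\xi_r)>8\epsilon N-1\ge7\epsilon N.$$

Imagine that the new move fights at all remaining audits. These duels are independent, and by (7) their expected lead is at least

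$$\frac1\theta\sum_{r>r_0}(\theta-2\xi_r-4\epsilon)\ge3\epsilon N.$$

By Hoeffding's inequality, the lead is below $2\epsilon N$ with probability at most $e^{-\epsilon^2N/2}\le\epsilon$.

Combining this with (9) and (10) gives

$$\Pr[\text{flagged}]\ge\Pr[F]+\Pr[H]-\epsilon\ge\frac{\theta r^*}N-\frac2N\sum_{r\le r^*}\xi_r-8\epsilon.$$

By (8), $\frac2N\sum_{r>r^*}\xi_r\ge\theta(1-r^*/N)-8\epsilon$. Adding the two inequalities proves (5).

Now remove the conditioning. By Lemma 3(a),

$$\Pr[\text{the guest for }c\text{ is flagged}]+e(\mathrm{Ride}(v,\mathcal C),z)\ge\theta-16\epsilon.\tag{11}$$

For (a), let $\mathcal C$ contain all the children. By Lemma 4, Search$(v)$ flags at most $3K/B=3\ell^{15}$ guests in expectation. It therefore flags more than $\ell^{16}$ with probability at most $3\epsilon$, and (a) follows from (11).

For (b), let $\mathcal C=\mathcal L$. By Lemma 4, the guest for $c$ is flagged with probability at most $3|\mathcal L|/B\le3\epsilon$, and (b) follows from (11). ∎

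**Lemma 6** *From any state, a* Ride *at level $j$ has expected cost at most $A_j$, and a* Search *has expected cost at most $2j\ell^4A_j\le\ell^5A_j$.*

**Proof:** At level 0, Ride costs $O(h_1)=O(\ell^{97})\le A_0$, and Search costs nothing. At level $j\ge1$, a sprint has expected cost at most $TA_{j-1}/2$. The expected cost of a Ride has four parts.

- The approach costs at most $10\epsilon KA_{j-1}$, by (2).
- The $NM$ sprints cost at most $KA_{j-1}$.
- The audits, including all retracing, cost at most $N(Nm+1)TA_{j-1}\le\epsilon KA_{j-1}$.
- The searches of the $Nm$ scouts cost at most $Nm\,\ell^5A_{j-1}=\epsilon KA_{j-1}$.

The total is at most $(1+12\epsilon)KA_{j-1}=A_j$.

A Search performs and retraces a Ride. In addition, each of its $K$ guests fights at most $N$ duels and searches at most once. Its expected cost is at most

$$2A_j+K\bigl(NT+2(j-1)\ell^4\bigr)A_{j-1}\le2j\ell^4A_j.\qquad∎$$

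**Theorem 7** *There is a randomized strategy $R$ with $\rho_1(R,n)=O(\log^{98}(2n))$.*

**Proof:** For bounded $n$, use the deterministic algorithm of [7]. Otherwise let $v$ be the root and $c$ a child containing $[-n,n]$. Call Ride$(v,\{c\})$ repeatedly, starting from $s$.

Suppose $u\ge L/n$. By Theorem 5(b), every call made before the wall is reached has speed at least $\frac12$. The increases of the clock in these calls, each capped at $2\sigma_J$, sum to at most $3n+2\sigma_J\le5n$. The expected number of calls is therefore at most $10n/\sigma_J$. By Lemma 6 and (2), their expected total cost is at most $20n\ell^{98}$.

Since $L$ is unknown, try $u=1,2,4,\dots$ in turn. Abandon an attempt after $80n\ell^{98}$ steps and walk back to $s$. An attempt has length $O(un\ell^{98})$. Once $u\ge L/n$, each attempt fails with probability at most $\frac14$. The expected lengths are thus bounded by a convergent geometric series, with sum $O(L\ell^{98})$. ∎

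### 4.6 Improving with each trip

Reusing the first path already gives the desired bound for $i\le\sqrt n$. For later trips we need a ratio that depends only on $n/i$. We obtain it by taking $w$ large, so that the tree has few levels. Exploration may now cost much more than the route it finds, and a simpler move suffices.

**Procedure** Race$(v)$. At level 0 this is Explore$(v)$. At higher levels:

1. Give each child weight 1, and perform a relay in $v$. Each sprint uses Race$(c)$, where the child $c$ is drawn with probability proportional to its weight.
2. At every audit, Race$(c)$ fights a duel for every child $c$. Multiply the weights by $1\pm\epsilon$ at the end of the round.
3. If the $NM$ sprints made more than $(1+\epsilon)K$ calls in all, retrace the entire route.

**Lemma 8** *Let $v$ have level $j$. Then* Race$(v)$ *costs at most $w\ell^{5j}A_j$, and its route has at most $A_j$ steps. During the move, the robot always knows a path of at most $3A_j$ steps back to its initial state $z$. If $z$ is near $v$ and $\gamma(z)\in v$, its speed at $z$ is at least $1-8j\epsilon$.*

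**Proof:** Level 0 follows from Lemma 2, so let $j\ge1$. The route has at most $5h_{j+1}+(1+\epsilon)KA_{j-1}\le A_j$ steps. The path back has at most $5h_{j+1}+(2K+T+3)A_{j-1}\le3A_j$ steps. There are at most $(2+\ell^4)K$ recursive calls, and the route of each is walked at most three more times. Together with the approach, this gives the bound on cost.

Put $\theta=1-8(j-1)\epsilon$. By (1) and (3), some child $c$ has $e(\mathrm{Race}(c),z')\ge\theta$ at all early states $z'$.

Of two independent sprints from the same state, each for a child drawn by weight, the first ends in a later column with probability at most $\frac12$. So the expected total weight never increases. By Jensen's inequality, the final weight of $c$ has expected logarithm at most $\ln K$. By (4), the expected lead of $c$ is at most $\epsilon N+\ell\ln K\le2\epsilon N$. It therefore loses at least $(\frac12-\epsilon)N$ duels in expectation. Lemma 3(b) with $\phi=\theta$ gives

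$$\theta(\tfrac12-\epsilon)N\le\mathbb E\sum_r\xi_r+2\epsilon N.$$

By Lemma 3(a), the relay has speed at least $\theta-6\epsilon$.

The number of calls in the $NM$ sprints has mean less than $K$. By Hoeffding's inequality, step 3 cancels the route with probability at most $e^{-\epsilon^2NM/2}\le\epsilon$. This lowers the speed by at most $2\epsilon$. ∎

As in Section 4.5 of [5], we now spread each exploration over many trips.

**Theorem 9** *There is a randomized strategy $R$ with $\rho_i(R,n)=O(\log^{98}(2n/i))$ for every $i\le n$. It also satisfies $\rho(R,n,k)=O(\log^{98}(2n/k))$ for every $k\le n$.*

**Proof:** We may assume that $n$ is large. The first trip uses Theorem 7. From then on the robot stores a path $\pi$ from $s$ to the wall, initially its first walk, and it makes every return trip along $\pi$. Let $\lambda_k$ be the length of $\pi$ after trip $k$, and put $f(k)=\log^{98}(2n/k)$.

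For each power of two $k$ with $\sqrt n\le k\le n$, trips $k+1,\dots,2k$ carry out one *probe*. Earlier trips simply follow $\pi$. Let $Q$ be the larger of $n/k$ and a sufficiently large constant, and take $w=\lceil n/Q^2\rceil$. Then

$$Q^2/2\le n/w\le Q^2,\qquad w\le2k/Q,\qquad\ell^{98}=O(f(k)).$$

Set $u=\lambda_k/(400n\ell^{98})$. If $u<1$, omit the probe. Otherwise the probe consists of $\lceil40n/\sigma_J\rceil$ successive calls of Race at the root, starting from $s$.

We have $w\ell^{5J}\le w(n/w)^{1/6}\le k$. By Lemma 8 and (2), the probe costs at most $100kn\ell^{98}$ steps, so its length is at most $k\lambda_k/2$. Throughout the probe the robot knows a path to $s$ of at most $100n\ell^{98}$ steps, and hence of length at most $\lambda_k/2$.

On each of the $k/2$ outbound trips, the robot walks to the point where it left the probe and continues it for a distance of up to $\lambda_k$. It then returns to $s$ and follows $\pi$. If the probe touches the wall, the trip and the probe end there, and the known path to $s$ replaces $\pi$. Each trip has length at most $3\lambda_k$.

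If $\lambda_k\ge400L\ell^{98}$, then $u\ge L/n$ and every call has speed at least $\frac12$. As in Theorem 7, the expected number of calls needed to reach the wall is at most $10n/\sigma_J$. The probe therefore succeeds with probability at least $\frac34$, in which case $\lambda_{2k}\le\lambda_k/2$. In all cases $\lambda_{2k}\le\lambda_k$. Thus

$$\mathbb E\,\lambda_{2k}\le\tfrac58\,\mathbb E\,\lambda_k+O(Lf(k)).$$

For $k\le2\sqrt n$, Theorem 7 gives $\mathbb E\,\lambda_k=O(Lf(k))$. Since $f(k/2^a)\le(1+a)^{98}f(k)$ and $\sum_a(5/8)^a(1+a)^{98}$ converges, the recurrence extends this bound to all powers of two $k\le n$. This proves the per-trip bound. Summing it over the ranges $k/2^{a+1}<i\le k/2^a$ gives the cumulative bound. ∎

## APPENDIX

### Proof of Lemma 2

Form a directed graph on the states, whose arcs are the steps aimed into $I(v)$. Give no outgoing arcs to states on the wall or $w$ columns beyond $z$. Every state has at most two outgoing arcs. Call a state *finished* once all its outgoing arcs have been walked. We explore the ball of radius $D$ about $z$ while staying close to $z$, in the manner of tethered exploration [11].

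Maintain a collection of known paths, called *pieces*, each with at most $D$ arcs. Together they contain every discovered state that is unfinished. Initially the only piece is $\{z\}$.

While some piece has a state reachable from $z$ by at most $D$ known arcs, go to that piece and traverse it. From each unfinished state on it, perform a depth-first search along unwalked arcs, backing up on meeting a state already discovered. If $D$ new arcs have been walked during this visit, stop and add the current depth-first stack as a new piece. If the traversal ends first, discard the piece. In either case return to $z$.

A visit costs $O(D)$ and keeps the robot within $3D$ known steps of $z$. By Fact 1, only $O(wD)$ arcs can be discovered. Each visit either walks $D$ new arcs and adds one piece, or removes a piece. Hence there are $O(w)$ visits, of total cost $O(wD)$.

At the end, by induction on distance, every state within $D$ arcs of $z$ is finished. The robot takes a route of at most $D$ steps to one such state in the latest possible column.

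For the speed, consider the sequence that aims each step at the current value of $\gamma$, and stops when the clock has increased by at least $w$. Its targets lie in $I(v)$, so its steps are arcs of the graph. By Fact 2, each slide decreases $|y-\gamma|$ by 1. There are at most $2w$ other steps. Before the last step, these steps and the changes in $\gamma$ increase $|y-\gamma|$ by at most $3w$ in total. Initially $|y-\gamma|\le4h_1+2h_0$. The sequence therefore has at most $4h_1+2h_0+5w\le D$ steps, and Explore ends at least as far to the right. ∎

### Proof of Lemma 4

Give the guest a potential $\Psi$. If the guest is flagged, $\Psi=B$. Otherwise $\Psi$ is its weight, plus 1 if it has not yet searched. Initially $\Psi=2$. Neither flagging nor resetting the weight increases $\Psi$. We show by induction that $\mathbb E\Psi\le2+r/N$ after round $r$. The lemma then follows from Markov's inequality.

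Condition on the sprints of all rounds before $r$, and on which were audited. Neither the guest nor team $r$ has influenced these, and all of these scouts have attended the same audits with independent coins. Their pairs of move and weight,

$$(P,W),\ (P_1,W_1),\ \dots,\ (P_m,W_m),$$

are therefore independent and identically distributed, with $0\le W\le B$. Write $\bar W=\mathbb EW$ and $\hat W=\frac1m\sum_aW_a$. If $\bar W=0$ the potential does not change, so assume $\bar W>0$.

For independent sprints of moves $P'$ and $P''$ from a state $z$, let $g_z(P',P'')$ be the probability that the first ends in a later column, minus the probability that the second does. Put

$$f_z(P'')=\mathbb E[W g_z(P,P'')]/\bar W\in[-1,1].$$

Since $g_z$ is antisymmetric, $\mathbb E[W_af_z(P_a)]=0$ for every fixed $z$.

Now also fix team $r$ and the state $z$ at which the audited sprint starts. The guest is independent of both. A tie counts as a loss, so the duel increases the guest's weight by at most $\epsilon\bar W\varphi$ in expectation, where

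$$\varphi=\frac{\sum_aW_af_z(P_a)}{\sum_aW_a}.$$

If all the weights are 0, we take $\varphi=f_z(P_1)$. In both cases $|\varphi|\le1$.

The state $z$ may depend on the team, so we bound $\bar W\varphi$ uniformly over the at most $n^4$ possible states:

$$\bar W\varphi\le\hat W\varphi+|\bar W-\hat W|\le\max_z\frac1m\sum_aW_af_z(P_a)+|\bar W-\hat W|.$$

We have $\mathbb EW^2\le B\bar W$, so the last term has expectation at most $\sqrt{B\bar W/m}$.

For the maximum, symmetrization introduces independent random signs at the cost of a factor 2. Given the team, each signed sum is sub-Gaussian with variance parameter at most $\sum_aW_a^2$. The standard maximal inequality bounds the expected maximum by

$$\frac2m\,\mathbb E\sqrt{2\ln(n^4)\sum_aW_a^2}\le2\sqrt{8\ell B\bar W/m}.$$

Thus the expected increase of $\Psi$ in round $r$ is at most $7\epsilon\sqrt{\ell B\bar W/m}$.

Finally, average over the earlier rounds. The induction hypothesis gives $\mathbb E\bar W\le\mathbb E\Psi\le3$. Since $m=\ell^6B$, Jensen's inequality bounds the expected increase by $7\sqrt3\,\ell^{-7/2}\le1/N$. ∎
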